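\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{introthm}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem{definition}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{applem}{Lemma}[section]

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\II}{\mathbb I}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
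\newcommand{\KR}{\mathbf{KR}}\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathsf 1}\newcommand{\sB}{\mathsf B}\newcommand{\sX}{\mathsf X}
\newcommand{\eps}{\varepsilon}\newcommand{\ori}{^{\mathrm{or}}}
\newcommand{\Tan}{\mathrm{Tan}}\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\Cat}{\mathrm{Cat}}\newcommand{\cat}{\mathrm{cat}}
\newcommand{\Alg}{\mathrm{Alg}}\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Res}{\mathrm{Res}}\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Sk}{\mathrm{Sk}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator*{\colim}{colim}

\title{Khovanov--Rozansky complexes of four-manifolds\\ via tunnels and cone points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a chain-level skein lasagna module. It is an invariant of smooth oriented four-manifolds with a link in the boundary, it takes values in chain complexes, and for the four-ball it is the Khovanov--Rozansky complex. The main step is to show that the equivariant $\mathfrak{gl}(N)$ complexes of links in $S^3$ form a homotopy coherent algebra over the topological lasagna operad, over the integers and for every $N\geq2$. The invariant has skein exact triangles and is glued along arbitrary three-manifolds by Hochschild homology. It is the limit of a spectral sequence which has the skein lasagna module of Morrison, Walker and Wedrich along its edge. Finally, we compute it for all one-handlebodies. For $S^1\times B^3$ and $N=2$ it gives Rozansky's homology of links in $S^1\times S^2$.
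\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Khovanov and Rozansky \cite{KR} attach to a link $L$ a complex $\KR(L)$ whose terms are invariants of planar graphs, called MOY-graphs or webs. Becker \cite{Be} identified the invariants of braid-like webs with stabilizations of Soergel bimodules. He also showed that closing up such a web amounts to computing morphisms out of the identity. He read this as a stable form of Hochschild cohomology and asked what that formalism can do for link homology. The principle behind his formula is that the morphisms between two tangles are the invariant of the link obtained by gluing them. This link lies in a $3$-sphere with no preferred top or bottom, which suggests that the theory is four-dimensional.

For homology groups this was made precise by Morrison, Walker and Wedrich \cite{MWW1}. A \emph{lasagna diagram} is a $4$-ball with some smaller $4$-balls removed, together with a surface which meets the inner spheres in links $L_1,\dots,L_m$ and the outer sphere in a link $L$. It induces a map
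\[
H\KR(L_1)\otimes\dots\otimes H\KR(L_m)\longrightarrow H\KR(L).
\]
Imposing these maps as local relations in a $4$-manifold $W$ yields the skein lasagna module $\mathcal S_0(W,L)$, which is strong enough to distinguish smooth structures \cite{ReW}.

Since homology is taken before gluing, this construction loses exactness. For instance, a one-handle only contributes the zeroth Hochschild homology of a homotopy category \cite{MaWW}. A chain-level version is asked for in \cite[Introduction]{MWW2} and \cite[Section 4]{We}.

\medskip
\noindent\textbf{Main Question:} \emph{Does the Khovanov--Rozansky complex itself extend to an invariant of smooth four-manifolds?}
\medskip

What is needed is a chain map for every lasagna diagram, a homotopy for every path of diagrams, and so on, all compatible with insertion. The closest earlier results concern braids: Stroppel and Wedrich \cite{SW} proved coherent naturality of the braiding on Soergel bimodules, and Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{LMGRSW} built a braided $(\infty,2)$-category from them. Coherence for link cobordisms in $\RR^3\times[0,1]$ is \cite[Conjecture 4.1]{We}, and it is an intermediate step below. For four-manifolds one must in addition allow arbitrary links at several inputs, and remove the dependence on a direction of time.

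Fix $N\geq2$ and put $R=\ZZ[X_1,\dots,X_N]^{\mathfrak S_N}$.

\begin{introthm}[see Theorem \ref{thm:main}]
The equivariant $\mathfrak{gl}(N)$ complexes of links in $S^3$ form an algebra over the topological lasagna operad, in the $\infty$-category of perfect complexes of graded $R$-modules and homogeneous maps. On homology it induces the lasagna algebra of \cite{MWW1,MWW2}.
\end{introthm}

\begin{introthm}[see Theorem \ref{thm:four}]
To each compact oriented smooth $4$-manifold $W$ with a framed oriented link $L\subset\partial W$ one can assign a complex $\bS(W,L)$ of graded $R$-modules, with a coherent action of diffeomorphisms, such that:
\begin{enumerate}
\item $\bS(B^4,L)\simeq\KR(L)$.
\item Over a field, the homology of $\bS(W,L)$ is the limit of a spectral sequence with $E^2_{0,*}=\mathcal S_0(W,L)$.
\item The skein exact triangles hold in every ball in $\partial W$.
\item If $W$ is cut open along a $3$-manifold $Y$, then $\bS(W,L)$ is the Hochschild complex of a dg category attached to $Y$, with coefficients in the invariant of the cut manifold.
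\end{enumerate}
\end{introthm}

\begin{introthm}[see Theorem \ref{thm:handle}]
For a link $L$ in the boundary of a one-handlebody $W$, the complex $\bS(W,L)$ is the Hochschild complex of a tensor product of web categories, with coefficients in the Khovanov--Rozansky complex of a diagram of $L$.
\end{introthm}

Thus ordinary Hochschild homology has a geometric meaning next to the stable version of \cite{Be}: it closes up a tangle in the boundary of $S^1\times B^3$ rather than in the boundary of $B^4$.

We sketch the proof of Theorem 1. Over the field $K=\QQ(X_1,\dots,X_N)$ the theory is semisimple and there are no higher homotopies. A \emph{planar} operation has a unique integral lift, because morphisms between webs lie in one cohomological degree. Every tangle becomes planar after drilling tunnels, and the space of ways to do so is contractible. This gives a three-dimensional structure. A cobordism is planar near each critical point, which gives the action of cobordisms. We then show that allowing surfaces with cone points amounts to adjoining morphisms freely. It follows that the structure obtained so far is equivalent to a lasagna algebra for parallelized $4$-balls. This algebra has a discrete automorphism group, and the only obstruction to $\SO(4)$-equivariance can be computed over $K$.

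Several ideas are borrowed. The rigidity of simple tangles is used in \cite{BN}, normalization in a semisimple deformation in \cite{Bl,ETW}, and the vanishing of negative Ext-groups as a source of coherence in \cite{LMGRSW}. Lemma \ref{lem:natural} is a form of the Kauffman trick of \cite{MWW1}. The spaces of tunnels and of cuts are modelled on \cite{GRW,GMTW}, the rectangles in Section \ref{ss:tunnels} come from \cite{LZ}, and the definition of $\bS(W,L)$ as a homotopy colimit follows the blob complex \cite{MoW}. We only treat links labelled by the vector representation, and we make no claim about the sensitivity of $\bS$ to exotic structures.

\medskip
\noindent\textbf{Structure:} Section \ref{sec:basics} collects the facts on foams that we use. Section \ref{sec:three} treats tangles with holes, and Section \ref{sec:movies} cobordisms and cone points. Section \ref{sec:lasagna} proves Theorem 1, and Section \ref{sec:four} proves Theorems 2 and 3. The appendix contains our conventions on families and a local-to-global lemma. It does not involve link homology and can be read first.

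\section{Basics on webs and foams}\label{sec:basics}

\subsection{Notation}

Operads and algebras are meant in the sense of \cite{HA}, and colimits are homotopy colimits. A dg category is enriched in complexes of $q$-graded $R$-modules. We suppress shifts of the $q$-grading.

Surfaces act by maps of nonzero $q$-degree. We therefore let $\cV$ be the symmetric monoidal $\infty$-category of perfect complexes of graded $R$-modules in which a morphism is an integer $d$ together with a map of $q$-degree $d$. The underlying $\infty$-category of a dg category is formed in the same way, and the label $d$ is kept when scalars are extended. Homotopy equivalences and isomorphisms of functors have $q$-degree zero.

Let $D^2\subset B^3$ be the horizontal disc. The letter $\eps$ denotes a sequence of signs with sum zero, placed at the roots of unity of the appropriate order on $\partial D^2$. A \emph{web} is a graph in $D^2$ made of oriented strands and wide edges. Let $\cW(\eps)$ be the graded additive category of webs with boundary $\eps$ and equivariant foams \cite{RW,ETW}. Let $\cK(\eps)$ be the dg category of perfect complexes over $\cW(\eps)$.

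We write $\sX^\pm$ for the two crossings, $\one$ for their oriented resolution, $\sB$ for the wide edge, and $\eps_\times$ for their common boundary. The complexes of the crossings are defined by the triangles
\begin{equation}\label{eq:triangles}
\sB\xrightarrow{\mathrm{unzip}}\one\to\sX^+\to\sB[1],
\qquad
\sB[-1]\to\sX^-\to\one\xrightarrow{\mathrm{zip}}\sB .
\end{equation}
Planar gluing defines $\KR(T)\in\cK(\eps)$ for every tangle diagram $T$. By \eqref{eq:triangles}, these objects generate $\cK(\eps)$ under cones, shifts and summands.

\begin{fact}[\cite{RW,ETW}; for integral coefficients see also {\cite[Section 2]{MWW2}}]\label{fact:foams}
\leavevmode
\begin{enumerate}
\item[(a)] Morphism modules in $\cW(\eps)$ are free of finite rank, and $\cW(\emptyset)$ is the category of such modules. Planar gluing is multilinear and associative, and planar isotopies act by natural isomorphisms. Reflection $\Gamma\mapsto\overline\Gamma$ is an anti-equivalence, and $\Hom(\Gamma,\Gamma')$ is naturally the module of the closed web $\overline\Gamma\cup\Gamma'$.
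\item[(b)] $\KR$ is a functor from oriented tangles and isotopy classes of oriented cobordisms to the homotopy category of $\cK(\eps)$, compatible with planar gluing. A link cobordism $\Sigma$ has $q$-degree $(1-N)\chi(\Sigma)$.
\end{enumerate}
\end{fact}

It follows that $\Hom(\KR(T),\KR(T'))\simeq\KR(\overline T\cup T')$. If $\overline T\cup T'$ is an unlink, the cohomology of this complex is free and lies in degree zero. It also follows, from the graded rank of the closed web, that the endomorphisms of $q$-degree zero of $\sB\sqcup(\text{strand})$ are the integers.

\subsection{Integral and generic coefficients}

For a pretriangulated dg category $\cC$, let $\cC_K$ be the idempotent completion of the category with the same objects and with morphisms $H^*\Hom\otimes_RK$. It is graded by cohomological degree. Put $\cD(\eps)=\cK(\eps)_K$. A \emph{colouring} takes values in $\{1,\dots,N\}$.

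\begin{fact}[\cite{RoW,ETW}]\label{fact:generic}
The category $\cD(\eps)$ is split semisimple. Up to shift, its simple objects correspond to the colourings of $\eps$ in which the signs of each colour add up to zero. The object $\KR(T)$ has one simple summand for each colouring of the components of $T$, namely a shift of the simple object given by the boundary colouring. Isotopies preserve these summands. A birth, death or saddle induces an isomorphism between two summands if the two colourings extend over it, and zero otherwise.
\end{fact}

In particular, every simple object occurs in a tangle. For $\eps_\times$ there are three kinds of simple objects. The \emph{monochrome} ones occur in $\one$ and $\sX^\pm$. The \emph{straight} ones, $(i,j)\to(i,j)$ with $i\neq j$, occur in $\one$ and $\sB$. The \emph{swapped} ones, $(i,j)\to(j,i)$, occur in $\sX^\pm$ and $\sB$. All multiplicities are one, so the maps in \eqref{eq:triangles} are isomorphisms on common summands.

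\section{Tangles with holes}\label{sec:three}

\subsection{The operads}

For $c\subset S^{d-1}$ let $C(c)=\{sx\mid 0<s\leq1,\ x\in c\}$. We define two operads at once. For $d=3$ the objects are the sequences $\eps$. For $d=4$ they are the oriented links in $S^3$.

\begin{definition}
An \emph{operation} $(c_1,\dots,c_m)\to c$ consists of the following:
\begin{enumerate}
\item orientation preserving embeddings $e_1,\dots,e_m\colon B^d\to B^d$ with disjoint images, called \emph{holes}, each of which is the identity or maps to the interior;
\item an oriented submanifold $\Sigma$ of codimension two, closed in $B^d\setminus\{e_i(0)\}_i$, such that $e_i^{-1}(\Sigma)=C(c_i)$ and $\Sigma=C(c)$ near $\partial B^d$.
\end{enumerate}
Operations are composed by insertion into holes. The resulting operads in spaces (Appendix \ref{app:families}) are denoted $\cO\ori$ for $d=3$ and $\cL\ori$ for $d=4$. The latter is the \emph{topological lasagna operad}.

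A \emph{parallelization} of a hole $e$ is a homotopy $h_u\colon B^d\to\mathrm{GL}_d^+(\RR)$ from $1$ to the derivative of $e$. Parallelizations are composed by the chain rule. The operads with parallelized holes are denoted $\cO$ and $\cL$.
\end{definition}

The operations of $\cO$ without holes are the tangles. An operation of $\cO\ori$ is a \emph{crossingless diagram} if $\Sigma\subset D^2$ and each $e_i$ maps $D^2$ into $D^2$, preserving orientation. A \emph{diagram} arises from a crossingless one by filling some holes with $\sX^\pm$. Planar gluing assigns to a diagram $P$ a dg functor
\[
G_P\colon\cK(\eps_1)\otimes\dots\otimes\cK(\eps_m)\to\cK(\eps),
\]
compatibly with composition. An operation of $\cO$ is \emph{planar} if its image in $\cO\ori$ lies in the path component of a crossingless diagram. The planar operations form a suboperad $\cP\subset\cO$.

\subsection{The action with generic coefficients}

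\begin{lem}\label{lem:natural}
Let $\gamma$ be a path in $\cO\ori$ between diagrams $P$ and $P'$.
\begin{enumerate}
\item[(a)] The isotopy maps $\gamma_T\colon\KR(P(T_1,\dots,T_m))\to\KR(P'(T_1,\dots,T_m))$ extend uniquely to a natural isomorphism $\gamma_*\colon(G_P)_K\to(G_{P'})_K$.
\item[(b)] The value of $\gamma_*$ on any tuple of webs comes from a homotopy equivalence over $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The maps $\gamma_T$ commute with cobordisms of the $T_i$ by Fact \ref{fact:foams}, and with the projections onto colourings by Fact \ref{fact:generic}.

As $S^2$ is simply connected, we can deform $\gamma$ so that the holes stay small and their discs stay horizontal and face up. By general position, $\gamma$ is then a composite of planar isotopies, Reidemeister moves away from the holes, and slides of a strand over or under a hole; compare \cite{RT}. Moves of the first two kinds are given by equivalences of dg functors, so both claims hold for them.

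Consider a slide across a hole of type $\eps_\times$, and discard the rest of the diagram. Up to second Reidemeister moves, the strand crosses the two incoming legs before the slide and the two outgoing legs after it. Each of the two functors $G,G'$ involved is $-\sqcup(\text{strand})$ followed by an equivalence.

Over $K$, the maps $\one\to\sX^+$ and $\sX^-\to\one$ live on monochrome summands, where they are multiples of cobordism maps. So they commute with the slide over $K$. They also commute with it over $R$, because the relevant morphism modules belong to unlinks and are torsion-free. Completing to morphisms of the triangles \eqref{eq:triangles}, we obtain homotopy equivalences
\[
\varphi^+,\varphi^-\colon G(\sB)\to G'(\sB).
\]
We have $\varphi^+=\pm\varphi^-$, since $G(\sB)$ has only scalar endomorphisms of degree zero. On a straight summand, $\varphi^+$ corresponds to $\gamma_\one$ under unzip and $\varphi^-$ corresponds to $\gamma_\one$ under zip. There $\mathrm{unzip}\circ\mathrm{zip}$ is a nonzero scalar, so $\varphi^+=\varphi^-$. Consequently the slide commutes with the crossing change
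\[
\kappa\colon\sX^+\to\sB[1]\to\sX^-[2],
\]
which is invertible on swapped summands.

Now let $\gamma$ be arbitrary. Treating one crossing of some $T_i$ as the only hole, we see that $\gamma_T$ commutes with $\kappa$ at this crossing. Two coloured tangles with the same coloured boundary are related by coloured cobordisms and changes of crossings between different colours. Indeed, one can stack the colours on top of each other, and within one colour any two oriented tangles with the same boundary are cobordant. All these steps are isomorphisms of simple summands. So the morphisms with which the $\gamma_T$ commute span all morphisms between tangles over $K$. This proves (a).

For (b), write each web as a crossingless diagram whose holes are filled with $\sB$. The isomorphisms $\gamma_*$ are compatible with composition, as this can be checked on tangles. We are thus reduced to a single slide across $\sB$. Both $\gamma_*$ and $\varphi^+$ commute with $\sB\to\one$ and with $\sX^+\to\sB[1]$. This determines them on the straight and on the swapped summands, so they agree.
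\end{proof}

\begin{cor}\label{cor:generic}
The categories $\cD(\eps)$ form an algebra over $\cO\ori$, and hence over $\cO$. The functors $\KR$ from tangles and isotopy classes of cobordisms to $\cD(\eps)$ form a morphism of algebras.
\end{cor}

\begin{proof}
An operation $P$ acts on tangles by insertion. To let it act on morphisms between them, choose a path $\gamma$ from $P$ to a diagram $P'$ and conjugate $G_{P'}$ by the maps $\gamma_T$. By Lemma \ref{lem:natural}(a), the result is independent of $\gamma$, and paths of operations act by natural isomorphisms. All coherence conditions are identities between isotopy maps, so they hold by Fact \ref{fact:foams}. Finally, pass to sums, shifts and summands.
\end{proof}

\subsection{Lifting a single operation}

\begin{definition}
A \emph{lift} of an operation $P$ of $\cO$ is a functor $G\colon\bigotimes_i\cK(\eps_i)\to\cK(\eps)$ in the $\infty$-category of dg categories, with an isomorphism from $G_K$ to the action of $P$. A path from $P$ to a diagram $P'$ makes $G_{P'}$ a lift of $P$. Lifts equivalent to one of these are \emph{admissible}.
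\end{definition}

Admissible lifts are closed under composition. Pairs of an operation and an admissible lift therefore form an operad $\cE$, with a map $\cE\to\cO$ which is the identity on objects. Call an operation \emph{rigid} if it is planar or one of the tangles $\sX^\pm$.

\begin{prop}\label{prop:rigid}
\leavevmode
\begin{enumerate}
\item[(a)] The space of admissible lifts of a rigid operation is contractible.
\item[(b)] Let $G$ be a lift of a crossingless diagram $P$. Suppose that on every tuple of webs the given isomorphism $G_K\cong(G_P)_K$ comes from a homotopy equivalence. Then $G$ is admissible.
\end{enumerate}
\end{prop}

\begin{proof}
By Morita theory \cite{To}, the space of functors $G$ is a union of components of the space of objects of a derived category of bimodules. The bimodule of $G$ is
\[
(\Gamma;\Gamma_1,\dots,\Gamma_m)\mapsto\Hom(\Gamma,G(\Gamma_1,\dots,\Gamma_m)).
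\]
For a lift as in (b), it has cohomology only in degree zero. This cohomology is torsion-free, and it is the same lattice in the bimodule of $(G_P)_K$ as the one defined by $G_P$. Bimodules in degree zero form an ordinary category. Hence the space of equivalences of lifts between $G$ and $G_P$ is a point, which proves (b).

By Lemma \ref{lem:natural}(b), every admissible lift of a crossingless diagram satisfies the hypothesis of (b). This gives (a) for planar operations. The admissible lifts of $\sX^\pm$ are all equivalent by Fact \ref{fact:foams}(b). Their automorphism spaces are contractible, because the endomorphism complex of $\sX^\pm$ has torsion-free cohomology in degree zero only.
\end{proof}

\subsection{Tunnels}\label{ss:tunnels}

A \emph{tunnel} for an operation $P=(e_i,\Sigma)$ of $\cO$ is a parallelized embedding $t$ of $B^3$ into the interior of $B^3$, disjoint from the holes, with $t^{-1}(\Sigma)=\sX^\pm$. Its \emph{core} is the image of the vertical segment joining the two strands. For a finite set $\tau$ of disjoint tunnels, let $P\setminus\tau$ be the operation in which they have become holes. We call $\tau$ \emph{full} if $P\setminus\tau$ is planar.

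There is an isotopy of self-embeddings of $(B^3,\sX^\pm)$ which shrinks the ball towards the core. So the homotopy types of our spaces do not change if we only ask that the cores be disjoint, and define fullness after shrinking. We do so in the next lemma.

\begin{lem}\label{lem:tunnels}
For a germ at $0\in\RR^n$ of a family of operations, the poset of germs of families of full sets of tunnels is contractible.
\end{lem}

\begin{proof}
If the central operation has the identity as a hole, the poset is a point. Otherwise this operation is ambiently isotopic to a diagram, and the crossings of the diagram give a full set. By general position its cores can be made disjoint from finitely many given cores, and by isotopy extension it extends over the germ. Applied to $P\setminus\tau$, this shows that every set $\tau$ can be enlarged to a full one by tunnels whose cores avoid finitely many given ones.

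Let $Q$ be a finite subposet. In what follows, each new tunnel is chosen so that its core avoids the cores occurring in $Q$ and those chosen before. Choose a new full set $\sigma$. By induction over $\tau\in Q$, choose a full set
\[
\rho(\tau)\supset\tau\cup\sigma\cup\bigcup_{\tau'<\tau}\rho(\tau').
\]
This is possible because the right hand side consists of $\tau$ and new tunnels. The map $\rho$ is monotone, and $\tau\subset\rho(\tau)\supset\sigma$ is a null-homotopy of the inclusion of $Q$.
\end{proof}

\begin{theorem}\label{thm:action}
The space of sections of $\cE\to\cO$ which are the identity on objects is contractible. In particular, the dg categories $\cK(\eps)$ form an $\cO$-algebra $\cK$ lifting $\cD$, in which a diagram $P$ acts by $G_P$.
\end{theorem}

\begin{proof}
We use the categories of operators $\cE^\otimes\to\cO^\otimes$. An object is a finite list of sequences $\eps$. A morphism discards some entries and feeds the others into operations. In both nerves we take the groupoid of lists as the space of objects, and lifts of diagrams are required to be the identity on lists. If only rigid operations occur in a diagram indexed by a poset, then its space of lifts is contractible by Proposition \ref{prop:rigid}.

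Let $M_{p,q}$ be the space of strings $A_0\to\dots\to A_p$ in $\cO^\otimes$, together with a chain $\tau^0\subset\dots\subset\tau^q$ of full sets of disjoint tunnels for each operation in each of the $p$ morphisms. Since $\cP$ is an operad, the union of full sets is full for a composite. So $M$ is a bisimplicial space. By Lemma \ref{lem:tunnels} and (A2) in the appendix,
\begin{equation}\label{eq:M}
\colim_q M_{p,q}\simeq N_p\cO^\otimes.
\end{equation}

Put $T_p=\{(i,j)\mid0\leq i\leq j\leq p\}$, with the product order. A point of $M_{p,q}$ defines a diagram $A\colon T_p\times[q]\to\cO^\otimes$ as follows. The list $A(i,j,k)$ consists of the holes of the composite $A_i\to A_j$ and of its tunnels from $\tau^k$. Increasing $i$ applies the operations $P\setminus\tau^k$. Increasing $j$ or $k$ discards the entries which are no longer used and creates the new tunnels by the operations $\sX^\pm$. This construction is natural in $p$ and $q$. On the diagonal $i=j$ it gives the original string, constant in $k$.

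On a rectangle $\{i\leq l\leq j\}\times[q]$ only rigid operations occur. The poset $T_p$ is the iterated homotopy pushout of its rectangles along their intersections; compare \cite{LZ}. To see this, write $\{i\leq l\}$ as the union of the downward closed set $\{i<l\}$ and the upward closed set $\{i\leq l\leq j\}$. If $j<l$, then the elements of the intersection between $(i,j)$ and $(l,j')$ form a poset with least element $(i,l)$. So the corresponding mapping space in the pushout is contractible. It follows that the space of lifts of $A$ is contractible.

Restrict such a lift to the diagonal $[p]\times[q]$. The edges in the direction $[q]$ lie over identities, whose admissible lifts form a contractible space. So the restriction amounts to a lift of the string. We obtain maps $M_{p,q}\to N_p\cE^\otimes$ over $N_p\cO^\otimes$, natural in $p$ and $q$. By \eqref{eq:M} they define a section. It preserves inert morphisms, as these consist of identity operations.

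Conversely, a section lifts all the diagrams $A$, and the construction above recovers it from these lifts. So the space of sections is a retract of a contractible space.
\end{proof}

\section{Movies and cone points}\label{sec:movies}

\subsection{Charts}

A \emph{movie} over an interval $U\subset\RR$ is an oriented surface $\Sigma\subset B^3\times U$, closed as a subset, which equals $C(\eps)\times U$ near $\partial B^3\times U$. Its slices are denoted $\Sigma_t$, and critical points are those of the time function. By Appendix \ref{app:movies}, movies define the $\infty$-category $\Tan(\eps)$ of tangles and cobordisms. Insertion into holes makes $\Tan$ an $\cO$-algebra in $\Cat_\infty$. By (A3) we may assume that all critical points are isolated.

For tangles $T,T'$ with boundary $\eps$, let $Z(T,T')\subset\RR^3\times\RR$ be the union of the open rays from the origin through
\[
T\times\{-1\}\ \cup\ \eps\times[-1,1]\ \cup\ T'\times\{1\}.
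\]
This is a smooth surface without critical points. It shows $T$ shrinking to a point and $T'$ growing out of it. Let $L(T,T')=Z(T,T')\cap S^3$, a link isotopic to $\overline T\cup T'$.

A \emph{moving ball} for $\Sigma$ is a family of parallelized holes $e_t$ such that the $e_t^{-1}(\Sigma_t)$ equal a fixed $C(\eps')$ near the boundary. Fix a finite family $a$ of triples $(\eps_i,T_i,T_i')$, possibly empty. A \emph{coupon} consists of an index $i$, a time $t_0$, a speed $\lambda>0$, and the germ at $t_0$ of a moving ball in which the slice at time $t_0+\lambda s$ is that of $Z(T_i,T_i')$ at time $s$. Let $\Tan_a$ be the $\cO$-algebra of movies which may have finitely many coupons. Simultaneous coupons must have disjoint balls.

\begin{definition}
A \emph{chart} for a movie is a finite set of disjoint moving balls which contain all critical points. Near the time of a coupon, the ball of this coupon must be one of them. We write $\tau\leq\tau'$ if each ball of $\tau$ is a hole in a ball of $\tau'$. The parts of the slices between $\tau$ and $\tau'$ are then operations of $\cO$.

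For movies without coupons, a chart is \emph{flat} if each of its balls satisfies $e_t^{-1}(\Sigma_t)\subset D^2$, and at each critical point the tangent planes of $\Sigma$ and of $e_t(D^2)$ agree as oriented planes. For flat charts we write $\tau\preceq\tau'$ if $\tau\leq\tau'$ and the operations in between are planar.
\end{definition}

\begin{lem}\label{lem:charts}
For a family of movies, the germs of charts at a given parameter and time form a nonempty, downward directed preordered set. The same holds for flat charts and $\preceq$.
\end{lem}

\begin{proof}
The slice in question has finitely many critical points. Near each of them, $\Sigma$ projects diffeomorphically onto a surface $S\subset B^3$, in which the slices are the level sets of a function. Take a small ball around the point whose horizontal disc is its intersection with $S$, oriented like $\Sigma$. By Sard's theorem we can make its boundary transverse to the slice. By isotopy extension we can reparametrize it, for nearby parameters and times, so that it becomes a flat moving ball. Give it any parallelization. These balls and the balls of the coupons at the given time form a chart $\tau$. If the former are small enough, then $\tau\leq\tau'$ for finitely many given charts $\tau'$.

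Suppose that $\tau'$ is flat, and use the coordinates $(u,z)\in\RR^2\times\RR$ of one of its balls. Near a critical point, $S$ is tangent to $D^2$. So it is the graph of a function $f(u)$, and $f$ vanishes on the slice. The shears $(u,z)\mapsto(u,z-sf(u))$, for $0\leq s\leq1$, fix the slice pointwise. They move the disc of the small ball into $D^2$, preserving orientation. Thus the operations between $\tau$ and $\tau'$ are planar.
\end{proof}

Let $Y_{a,r}$ be the $\cO$-algebra of movies with coupons and a chain of charts $\tau_0\leq\dots\leq\tau_r$. Let $Y^\flat_r$ be the one of movies with a chain of flat charts $\tau_0\preceq\dots\preceq\tau_r$. Both are simplicial in $r$. Geometric realizations of algebras are computed on underlying categories, so Lemmas \ref{lem:charts} and \ref{lem:local} give equivalences of $\cO$-algebras
\begin{equation}\label{eq:resolutions}
\colim_rY_{a,r}\simeq\Tan_a,\qquad\colim_rY^\flat_r\simeq\Tan.
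\end{equation}

A movie with a chart is the same as a time-dependent operation with a movie in each hole. Time-dependent operations are homotopy equivalent to constant ones, and the symmetric groups permute holes freely. Hence the $Y$'s are described by composition products. For instance, $Y_{\emptyset,r}=\cO^{\circ(r+1)}\circ\Tan$ is the bar resolution of $\Tan$.

\subsection{Lifting cobordisms}

\begin{theorem}\label{thm:functor}
The space of morphisms of $\cO$-algebras $F\colon\Tan\to\cK$ lifting the morphism $\Tan\to\cD$ of Corollary \ref{cor:generic} is contractible. On homotopy categories, $F$ is the functor $\KR$.
\end{theorem}

\begin{proof}
Let $\Flat\subset\Tan$ be the $\cP$-algebra formed by the full subcategories of planar tangles. If $T$ and $T'$ are planar, then $\overline T\cup T'$ is an unlink. So the planar tangles span ordinary categories inside the $\cK(\eps)$, and these map faithfully to the $\cD(\eps)$. A morphism of $\cP$-algebras $\Flat\to\cK$ is prescribed on objects, because tangles are operations without holes. Hence the space of such morphisms lifting $\Flat\to\cD$ is empty or contractible. It is nonempty, as cobordism maps are defined over $R$.

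Let $\iota_!$ be the left adjoint of restriction from $\cO$-algebras to $\cP$-algebras. We have just shown that the space of lifts of the composite $\iota_!\Flat\to\Tan\to\cD$ is contractible. The algebra $\iota_!\Flat$ is the realization of the bar construction $\cO\circ\cP^{\circ r}\circ\Flat$. Cutting a movie along a chain of flat charts defines a simplicial map from $Y^\flat_r$ to this bar construction, over $\Tan$. By \eqref{eq:resolutions}, the counit $\iota_!\Flat\to\Tan$ has a section. So the space of lifts $F$ is a retract of a contractible space.

By Proposition \ref{prop:rigid}, crossingless diagrams act on $\cK$ by planar gluing. This identifies $F(T)$ with $\KR(T)$ for every tangle diagram $T$, compatibly with gluing. It remains to compare the two maps assigned to a single Reidemeister or Morse move in a small disc. They agree over $K$ and lie in the homology of an unlink, so they agree.
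\end{proof}

\subsection{Cone points are free generators}

\begin{prop}\label{prop:free}
The $\cO$-algebra $\Tan_a$ is obtained from $\Tan$ by freely adjoining one morphism $T_i\to T_i'$ for each triple in $a$.
\end{prop}

\begin{proof}
Let $E$ be the family of categories with one arrow $[1]$ at $\eps_i$ for each $i$, and let $\partial E$ consist of the endpoints. The claim is that $\Tan_a$ is the pushout of
\[
\Tan\longleftarrow\Free(\partial E)\longrightarrow\Free(E).
\]
The left map factors through $Y_{\emptyset,0}=\Free(\Tan)$, and so, by degeneracies, through the whole bar resolution $Y_{\emptyset,r}=\Free(\cO^{\circ r}\circ\Tan)$. Since colimits commute with each other, the pushout is the realization of
\[
\Free(H_r),\qquad H_r=(\cO^{\circ r}\circ\Tan)\sqcup_{\partial E}E.
\]
The cones $Z(T_i,T_i')$ define a simplicial map $\Free(H_r)\to Y_{a,r}$. By \eqref{eq:resolutions}, it suffices to show that this is an equivalence for each $r$.

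Cutting along the outermost chart gives $Y_{a,r}=\Free(H_r')$. Here $H_r'$ is the category of movies in a single ball with $r$ nested charts, in which the ball of each coupon is the whole ball. Near the time of such a coupon, all the charts consist of the whole ball as well. In $H_r'$ two coupons can never be simultaneous. Cut a movie just before and just after each coupon. Times and speeds form contractible spaces, so the space of morphisms from $x$ to $y$ in $H_r'$ is
\[
\coprod_{k\geq0}\ \coprod_{i_1,\dots,i_k}\Hom(x,T_{i_1})\times\Hom(T_{i_1}',T_{i_2})\times\dots\times\Hom(T_{i_k}',y),
\]
where the morphism spaces are those of $\cO^{\circ r}\circ\Tan$. This is the formula for freely adjoining arrows to an $\infty$-category. Hence $H_r\simeq H_r'$.
\end{proof}

\section{The lasagna algebra}\label{sec:lasagna}

\subsection{Lasagna algebras as categories}\label{ss:res}

Let $\cU$ be a presentably symmetric monoidal $\infty$-category. A \emph{tangle theory} in $\cU$ is an $\cO$-algebra $\cC$ in $\cU$-enriched $\infty$-categories \cite{GH}, together with an essentially surjective morphism of algebras from $\Tan$ to the underlying categories of $\cC$. Equivalently, the space of objects of $\cC(\eps)$ is fixed to be the space of tangles. Let $\Th(\cU)$ be the $\infty$-category of tangle theories.

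We first turn $\cL$-algebras into tangle theories. Let $\cG$ be the symmetric monoidal envelope of $\cL$, whose objects are lists of links. A \emph{skein} in a $4$-manifold is defined like an operation of $\cL\ori$, with the outer ball replaced by this manifold. In a part of $\RR^4$ we can ask for parallelized holes. The spaces of such skeins with a given boundary form a presheaf on $\cG$.

For $I\in\II$ (Appendix \ref{app:movies}), consider parallelized skeins in $B^3\times\RR$ which are defined near the convex hull of $I$, equal $C(\eps)\times\RR$ near the boundary, and have neither critical points nor holes over $I$. They form a category, with a morphism $\sigma\to\sigma'$ for each way of obtaining $\sigma$ by inserting operations into the holes of $\sigma'$. If $I$ has $p$ gaps, listing the holes in each gap gives a functor to $\cG^p$.

As $I$ varies, we get a Segal object in $\Cat_\infty$ over the bar construction of $\cG$. In degree zero it is the space of tangles. This is the same as a category enriched in $(\Cat_\infty)_{/\cG}$; see \cite{GH,Ha}. We change the enrichment to presheaves on $\cG$ with Day convolution, by the symmetric monoidal functor which sends a diagram in $\cG$ to the colimit of the corresponding representable presheaves. Then $\Hom(T,T')$ is the presheaf of skeins in $B^3\times[-1,1]$ from $T$ to $T'$. It is represented by $L(T,T')$. The operad $\cO$ acts on the whole construction by insertion, and $\Tan$ maps to it as the skeins without holes.

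An $\cL$-algebra $A$ in $\cU$ is a symmetric monoidal functor $\cG\to\cU$. Applying it to the morphism objects, we obtain a functor
\[
\Res\colon\Alg_\cL(\cU)\to\Th(\cU),\qquad\Hom_{\Res A}(T,T')=A(L(T,T')).
\]

\begin{theorem}\label{thm:res}
The functor $\Res$ is an equivalence.
\end{theorem}

\begin{proof}
Both sides have a forgetful functor to $\prod_{(\eps,T,T')}\cU$, and $\Res$ commutes with these. They are conservative; on the left this holds because every link is isotopic to some $L(\emptyset,T')$. They preserve limits and sifted colimits; on the right this holds because enriched categories with a fixed space of objects are algebras over an operad \cite{GH}. So both are monadic. By \cite[Corollary 4.7.3.16]{HA}, it suffices to show that
\begin{equation}\label{eq:comparison}
\Free_{\Th}(u)\to\Res(\Free_\cL(u))
\end{equation}
is an equivalence for each family $u$. Using filtered colimits, we may assume that $u$ consists of objects $u_1,\dots,u_m$ placed at a finite family $a$ of triples.

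A symmetric monoidal left adjoint $f\colon\cU\to\cU'$ and its right adjoint induce an adjunction on either side, compatible with the forgetful functors. So $f$ commutes with the free functors and preserves \eqref{eq:comparison}. We may therefore assume that $\cU$ is freely generated by $u_1,\dots,u_m$. Then $\cU$ is the category of spaces over the free $\mathbb E_\infty$-space on $m$ points. Its forgetful functor to spaces is a conservative symmetric monoidal left adjoint. This reduces us to the case where $\cU$ is the category of spaces and each $u_i$ is a point.

In this case, the source of \eqref{eq:comparison} is $\Tan_a$ by Proposition \ref{prop:free}. The target is the algebra of movies with parallelized four-dimensional holes, each labelled by an index $i$ and containing the cone $Z(T_i,T_i')$. Both map to the algebra of movies in which only the germs of the holes at their centres are recorded. These maps are morphisms under $\Tan$ and respect the generators, so it is enough to see that they are equivalences.

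For the target this follows by shrinking the holes. For the source, shrinking replaces each coupon by its germ at the cone point, which is a parallelized germ of an embedding that preserves time slices. At a given point, parallelized germs form a contractible space, whether or not they are required to preserve slices. So the two spaces of configurations of germs are equivalent. By isotopy extension, the spaces of movies are fibrations over them, and the fibres are the same.
\end{proof}

We apply this with $\cU$ the category of presheaves on $\cV$. The full subcategories of tangles in $\cK$, together with the morphism $F$ of Theorem \ref{thm:functor}, form a tangle theory. Its morphism objects lie in $\cV$. Theorem \ref{thm:res} turns it into an algebra
\[
\cA\in\Alg_\cL(\cV),\qquad\cA(L(T,T'))=\Hom_\cK(\KR(T),\KR(T')).
\]

\subsection{Removing the parallelizations}

\begin{prop}\label{prop:aut}
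The space $\Aut(\cA)$ is discrete, and it acts faithfully on $H^*\cA\otimes_RK$.
\end{prop}

\begin{proof}
We must show that the space of automorphisms acting trivially on $H^*\cA\otimes_RK$ is contractible. An automorphism of a nonzero perfect complex has $q$-degree zero. Passing to perfect complexes is symmetric monoidal, and tangles generate $\cK$. So by Theorem \ref{thm:res}, the space in question consists of the automorphisms of the pair $(\cK,F)$ over $\cD$. By Theorem \ref{thm:functor}, we can forget $F$.

Let $g$ be an automorphism of the algebra $\cK$ over $\cD$. Its components $g_\eps$ are lifts of the identity operations, and we claim that they are admissible. As tangles are operations, the isomorphism $g_K\cong\mathrm{id}$ comes from a homotopy equivalence on each tangle. These equivalences commute with $\one\to\sX^+$, since this holds over $K$ and the morphism module is torsion-free. As in Lemma \ref{lem:natural}, they extend to an equivalence $g(\sB)\simeq\sB$ which induces the given isomorphism over $K$. Since $g$ commutes with planar gluing, the same is true for every web. The claim follows from Proposition \ref{prop:rigid}(b).

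Thus our space maps to the product of the spaces of admissible lifts of the identities. This product is contractible. The fibre is the loop space of the space of sections in Theorem \ref{thm:action}, which is contractible as well.
\end{proof}

\begin{theorem}\label{thm:main}
The algebra $\cA$ extends canonically to an $\cL\ori$-algebra in $\cV$. It has $\cA(L)\simeq\KR(L)$, and an operation with surface $\Sigma$ outside the holes has $q$-degree $(1-N)\chi(\Sigma)$. On homology it induces the lasagna algebra of \cite{MWW1,MWW2}, up to the normalization of gradings.
\end{theorem}

\begin{proof}
Let $B\SO(4)^\sqcup$ be the operad whose space of $m$-ary operations is $\SO(4)^m$. Taking the derivatives of the holes gives a map $\cL\ori\to B\SO(4)^\sqcup$. Its pullback to the commutative operad is $\cL$. The diagonal $B\SO(4)\times\mathrm{Fin}_*\to B\SO(4)^\sqcup$ is an approximation in the sense of \cite[Section 2.3.3]{HA}, and so is its pullback to $\cL\ori$. That pullback is a family of operads over $B\SO(4)$ with fibre $\cL$. By \cite[Theorem 2.3.3.23]{HA},
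\[
\Alg_{\cL\ori}(\cV)\simeq\Alg_\cL(\cV)^{h\SO(4)}.
\]

Since $\SO(4)$ is connected, it preserves the component $B\Aut(\cA)$ of the space of algebras. We need a section of the resulting fibration
\[
B\Aut(\cA)\to E\to B\SO(4).
\]
The base is simply connected, and the fibre is aspherical by Proposition \ref{prop:aut}. Suppose that the connecting map $\pi_1\SO(4)\to\Aut(\cA)$ vanishes. Then the universal cover of $E$, based at $\cA$, maps to $B\SO(4)$ by an equivalence, and this gives the section.

The generator of $\pi_1\SO(4)$ acts on $\cA(L)$ by the identity operation with the nontrivial parallelization. The map $\pi_1\SO(3)\to\pi_1\SO(4)$ is surjective. So on $\Hom(T,T')$ this automorphism is induced by the identity operation of $\cO\ori$, equipped with the nontrivial parallelization. The action on $\cD$ factors through $\cO\ori$. Hence the automorphism is trivial on $H^*\cA\otimes_RK$, and it is trivial by Proposition \ref{prop:aut}.

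It remains to identify the operations. We may assume that all links have the form $L(\emptyset,T)$, and regard the outer ball as $B^3\times[-1,1]$. Move the holes so that they lie side by side. By general position, the surface misses the segments from the holes straight down to the bottom face. Pushing it away from these segments, we write the operation as a split union followed by a cobordism in $B^3\times[0,1]$. The split union is a planar operation and acts by the tensor product. The cobordism acts by $F$, hence by $\KR$ on homology. This gives the degree, and it is also how these operations act in \cite{MWW1,MWW2}.
\end{proof}

\section{Four-manifolds}\label{sec:four}

\subsection{The invariant and its gluing formula}

To match the conventions of \cite{MWW1}, links and surfaces carry normal framings from now on. We pull $\cA$ back to the corresponding operad by forgetting them.

\begin{definition}
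Let $W$ be a compact oriented smooth $4$-manifold and $L\subset\partial W$ a link. Let $\Sk(W,L)$ be the $\infty$-category of elements of the presheaf of skeins in $W$ with boundary $L$. Define
\[
\bS(W,L)=\colim_{(\Sigma;L_1,\dots,L_m)\in\Sk(W,L)}q^{(1-N)\chi(\Sigma)}\,\cA(L_1)\otimes_R\dots\otimes_R\cA(L_m).
\]
The shifts give all maps in this diagram degree zero, and the colimit is taken in the derived $\infty$-category of graded $R$-modules.
\end{definition}

Families of diffeomorphisms act on families of skeins, so $\bS(W,L)$ is coherently functorial for diffeomorphisms.

Let $Y$ be a compact oriented $3$-manifold with a set $\eps$ of signed points on its boundary. The construction of Section \ref{ss:res} applies to skeins in $Y\times\RR$, now without parallelizations. Evaluating on $\cA$ gives a dg category $\cC(Y,\eps)$. Its objects are the tangles in $Y$, and its morphism complexes are the invariants of $Y\times[0,1]$. For $Y=B^3$ the presheaves involved are representable, so $\cC(B^3,\eps)$ is equivalent to the full subcategory of tangles in $\cK(\eps)$.

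If $Y\subset\partial W$, we can attach a collar on $Y$ and let $W$ play the role of an additional first gap. This makes $T\mapsto\bS(W,L'\cup T)$ a module over $\cC(Y,\eps)$, for any tangle $L'$ in the rest of $\partial W$. Two copies of $Y$ with opposite orientations give a bimodule.

\begin{theorem}\label{thm:four}
\leavevmode
\begin{enumerate}
\item[(a)] $\bS(B^4,L)\simeq\KR(L)$.
\item[(b)] Let $k$ be a field, made into an $R$-algebra by $X_i=0$. There is a convergent spectral sequence
\[
E^2_{p,*}=H_p\Big(\Sk(W,L);\ \bigotimes_iH\KR(L_i;k)\Big)\ \Longrightarrow\ H(\bS(W,L)\otimes_Rk),
\]
and $E^2_{0,*}$ is the skein lasagna module $\mathcal S_0(W,L;k)$, up to regrading.
\item[(c)] For a ball in $\partial W$, the assignment $T\mapsto\bS(W,L'\cup T)$ extends to an exact functor on $\cK(\eps)$. In particular, there are exact triangles
\begin{gather*}
\bS(W,L'\cup\sB)\to\bS(W,L'\cup\one)\to\bS(W,L'\cup\sX^+),\\
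\bS(W,L'\cup\sX^-)\to\bS(W,L'\cup\one)\to\bS(W,L'\cup\sB).
\end{gather*}
\item[(d)] Suppose that $(W,L)$ is obtained from $(W',L')$ by attaching $(Y,\eps)\times[0,1]$ along both ends. Then $\bS(W,L)$ is the Hochschild complex of $\cC(Y,\eps)$ with coefficients in the bimodule
\[
(T,T')\mapsto\bS(W',L'\cup T\cup\overline{T'}).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The presheaf of skeins in $(B^4,L)$ is represented by $L$. So $\Sk(B^4,L)$ has a terminal object.

(b) Filter the diagram by its connective covers and apply the K\"unneth formula. The filtration is exhaustive. Colimits preserve connectivity, so it is bounded below in each degree, and the spectral sequence converges. The column $E^2_{0,*}$ is the ordinary colimit of the homology groups over skeins. By Theorem \ref{thm:main}, this is the skein lasagna module; see \cite[Section 2.4]{We} for its description as a colimit.

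(c) A module over a dg category extends to an exact functor on perfect complexes. The perfect complexes over $\cC(B^3,\eps)$ are $\cK(\eps)$. Now apply this functor to \eqref{eq:triangles}.

(d) For $I\in\II$ with $I\subset(0,1)$, let $M(I)$ be the presheaf of skeins in $(W,L)$ which have no holes and no critical points in $Y\times I$. We claim that $\colim_IM(I)$ is the presheaf of all skeins. This can be checked for a fixed list of input links, and we may replace the holes by their germs at the centres. For a germ of a family of skeins, the permitted $I$ form a poset which is closed under unions and is nonempty by Sard's theorem. So this poset is contractible, and the claim follows from (A2).

If $I$ has $p+1$ components, a skein in $M(I)$ falls into a skein in $W'$ and $p$ skeins in copies of $Y\times[0,1]$. These match along tangles $T_0,\dots,T_p$. Hence $M(I)$ is the colimit, over the space of such tangles, of the Day convolution of the $p+1$ presheaves of pieces. Evaluation on $\cA$ preserves colimits and tensor products. By Lemma \ref{lem:delta}, $\bS(W,L)$ is therefore the realization of
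\[
[p]\mapsto\colim_{T_0,\dots,T_p}\ \bS(W',L'\cup T_0\cup\overline{T_p})\otimes\Hom(T_0,T_1)\otimes\dots\otimes\Hom(T_{p-1},T_p).
\]
The face maps forget a cut. By construction they are the compositions and the two module structures, so this is the Hochschild complex.
\end{proof}

\subsection{A detailed example: one-handlebodies}

Let $W$ be obtained from $B^4$ by attaching $k$ one-handles. A link $L\subset\partial W$ which is not null-homologous in $W$ bounds no skein, and then $\bS(W,L)=0$. Any other link is presented by a diagram
\[
P\colon(\eps_1,\overline\eps_1,\dots,\eps_k,\overline\eps_k)\to\emptyset
\]
whose holes are the feet of the handles. The two feet of a handle are identified by the reflection $r$ in a vertical plane, and $\overline\eps$ is $r(\eps)$ with the opposite signs.

\begin{theorem}\label{thm:handle}
Up to a shift of the $q$-grading, $\bS(W,L)$ is the Hochschild complex of $\cW(\eps_1)\otimes\dots\otimes\cW(\eps_k)$ with coefficients in the complex of bimodules
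\[
(\Gamma_1,\dots,\Gamma_k;\Gamma_1',\dots,\Gamma_k')\mapsto G_P(\Gamma_1,\overline{\Gamma_1'},\dots,\Gamma_k,\overline{\Gamma_k'}).
\]
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:four}(d) with $Y$ a union of $k$ balls. View $W'=B^4$ as $B^3\times[-1,1]$, with $P$ in its top face. Collars on the holes can be extended by a product over the rest of this face. So, as a module over the categories of the $2k$ holes, the invariant of $W'$ is $\Hom(\emptyset,P(-))$. By Theorem \ref{thm:action}, this is $G_P$.

At the second foot of a handle, the category $\cC(B^3,\eps)$ acts through the orientation preserving diffeomorphism $(x,t)\mapsto(rx,-t)$. On perfect complexes this gives an equivalence $\delta\colon\cK(\eps)^{\mathrm{op}}\to\cK(\overline\eps)$. To identify it, let $U\colon(\eps,\overline\eps)\to\emptyset$ be the crossingless diagram which joins two mirror image holes by parallel arcs. For this diagram, $W'$ is itself the product $(B^3,\eps)\times[0,1]$, with the holes as its two ends. Therefore
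\[
G_U(x,\delta y)\simeq\Hom(y,x)
\]
as bimodules. By Fact \ref{fact:foams}(a), reflection of webs satisfies the same equation, and $G_U$ is a perfect pairing. By the Yoneda lemma, $\delta$ is the reflection.

Finally, $\cC(B^3,\eps)$ and $\cW(\eps)$ have the same perfect complexes, and Hochschild homology is Morita invariant.
\end{proof}

For $N=2$ and $X_i=0$, the category $\cW(\eps)$ is Morita equivalent to an arc algebra \cite{BHPW}. For $k=1$, the formula above is then the $\mathfrak{gl}(2)$ form of Rozansky's definition of the homology of links in $S^1\times S^2$ \cite{Ro}. See \cite{Wi} for the extension of that theory to several handles.

\begin{ex}
Let $L\subset S^1\times S^2$ consist of two parallel circles $S^1\times\mathrm{pt}$ with opposite orientations, and specialize to $\QQ$ with $X_i=0$. Every web with boundary $(+,-)$ is a sum of shifted arcs, and the endomorphism ring of the arc is $\QQ[x]/(x^N)$. Hence
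\[
H_j\big(\bS(S^1\times B^3,L)\otimes_R\QQ\big)=\mathrm{HH}_j\big(\QQ[x]/(x^N)\big).
\]
This has dimension $N$ for $j=0$ and dimension $N-1$ for every $j>0$. For $N=2$ the skein lasagna module of this pair is finite-dimensional \cite{MaWW}. So the higher columns of the spectral sequence do contribute, and $\bS$ is not a reformulation of $\mathcal S_0$.
\end{ex}

\appendix

\section{Families}\label{app:families}

All spaces of geometric objects in this paper are specified by their smooth families over manifolds $V\cong\RR^n$. Conditions of the form ``near a subset'' are required locally uniformly in $V$. This gives a presheaf $X$ on such manifolds. The associated space is its \emph{shape} $|X|=\colim_VX(V)$, which is also the realization of the simplicial set of families over extended simplices. A \emph{stalk} of $X$ consists of the germs of families at $0\in\RR^n$. We use the following standard facts.
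\begin{enumerate}
\item[(A1)] The shape preserves colimits and finite products. For spaces of embeddings and of submanifolds it gives the usual homotopy types \cite{Bu}.
\item[(A2)] A map of presheaves of spaces which is an equivalence on all stalks is an equivalence on shapes \cite{Du,DI}.
\item[(A3)] A map of sheaves is an equivalence on shapes if every family in the target can be deformed to one coming from the source, relative to a closed set near which a lift is given \cite[Section 2.4]{MW}.
\end{enumerate}

Our arguments by shrinking are applications of (A3). So is the restriction to movies with isolated critical points. Indeed, functions with a critical point of infinite multiplicity have infinite codimension \cite{Tou}. By jet transversality, a small relative perturbation of the time function removes such points from a family.

\section{Categories of movies}\label{app:movies}

Let $\II$ be the poset of nonempty finite unions of nondegenerate compact intervals in $\RR$, and let $\widehat I$ be the convex hull of $I$. Taking the ordered set of components gives a functor $\pi\colon\II\to\Delta$. Call a presheaf on $\II$ \emph{locally constant} if it inverts the inclusions which are bijective on components.

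\begin{applem}\label{lem:delta}
If $X$ is locally constant, then $X\to\pi^*\pi_!X$ is an equivalence.
\end{applem}

\begin{proof}
The poset of $n$ disjoint nondegenerate compact subintervals of a given interval is contractible. This follows from \cite[Theorem A.3.1]{HA}, applied to the cover of the convex set $\{t_1<\dots<t_n\}$ by open boxes. Now $(\pi_!X)_p$ is the colimit of the $X(I)$ over pairs $(I,f\colon[p]\to\pi I)$. By the first remark, the pairs with $f$ bijective are cofinal and form a contractible poset. On this poset $X$ inverts all morphisms.
\end{proof}

For any of our kinds of movies, call a time \emph{singular} if a critical point or a coupon occurs at it. Let $X(I)$ consist of the germs along $V\times\widehat I$ of families with no singular time in $I$. Reparametrizing time shows that $|X|$ is locally constant. Together with isotopy extension, it shows that $\pi_!|X|$ is the usual Segal space of cobordisms, as in \cite{GMTW}. The associated $\infty$-category is the coend
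\[
\cat(X)=\int^{I\in\II}|X(I)|\times\pi I,
\]
where $\pi I$ is regarded as a category. The functor $\cat$ preserves colimits. By Lemma \ref{lem:delta}, it preserves finite products of locally constant presheaves, and hence algebra structures.

\begin{applem}\label{lem:local}
Suppose that the singular times of each movie are discrete. Suppose that each family carries a sheaf of preordered sets on its domain in $V\times\RR$, compatible with change of $V$, whose stalks are nonempty and downward directed. Let $Y_r(I)$ consist of the families in $X(I)$ together with a chain of $r+1$ sections near $V\times\widehat I$. Then
\[
\colim_r\cat(Y_r)\to\cat(X)
\]
is an equivalence.
\end{applem}

\begin{proof}
We first reduce to stalks. The category $\cat(X)$ is the colimit over $V$ of the coends formed for fixed $V$. A functor out of it is therefore a map from this presheaf of categories to a constant presheaf. Regard categories as complete Segal spaces, which is compatible with filtered colimits. By (A2), maps to a constant presheaf do not distinguish stalkwise equivalent presheaves. So we may replace $X$ and $Y_r$ by their stalks, which are presheaves of sets on $\II$.

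Next we reduce to a single movie. Consider pairs $(J,\Sigma)$ of a compact interval and a germ of a family along $\{0\}\times J$ for which the endpoints of $J$ are not singular. They are ordered by restriction. Let $S\subset J$ be the finite set of singular times. Let $X_{J,\Sigma}(I)$ be a point if $I\subset J\setminus S$, and empty otherwise. Then $X=\colim X_{J,\Sigma}$, because for fixed $I$ each component of the relevant poset has a least element, with $J=\widehat I$. Colimits of presheaves are stable under pullback, so we may assume that $X=X_{J,\Sigma}$.

For a presheaf of spaces $H$ on the open intervals of $\RR$, put
\[
\Phi(H)=\int^{I\subset J\setminus S}\Big(\colim_{U\supset\widehat I}H(U)\Big)\times\pi I.
\]
If $H$ is represented by $U$, then $\Phi(H)$ is the linearly ordered set $\pi_0(U\cap J\setminus S)$. This is the free category on a graph with space of vertices $U\cap J\setminus S$ and one edge for each point of $U\cap S$. Both $\Phi$ and the formation of free categories preserve colimits. So in general $\Phi(H)$ is free on a graph whose space of vertices is the shape of $H|_{J\setminus S}$, and whose space of edges is the disjoint union of the stalks $H_s$ for $s\in S$. By \cite{DI}, it follows that $\Phi$ inverts maps which are equivalences on the stalks at points of $J$.

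Let $H$ be the realization of the nerve of the given sheaf of preordered sets along $\{0\}\times J$. Its stalks are contractible. Hence
\[
\colim_r\cat(Y_r)=\Phi(H)\simeq\Phi(\mathrm{pt})=\cat(X).\qedhere
\]
\end{proof}

\end{document}
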